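\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\ep}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathcal{G}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}
\title[Aviles Giga functionals with degenerate potentials]
{Compactness and its failure for Aviles Giga functionals with degenerate potentials via ODE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $W(p)=(1-|p|^2)^2$ the planar energy $I_\ep(u)=\int_\Omega \ep^{-1}W(Du)+\ep|D^2u|^2\,dx$ is the Aviles Giga functional. Ambrosio, De Lellis, Mantegazza and DeSimone, Kohn, M\"uller, Otto proved that its sequences of bounded energy have precompact gradients. Their arguments need $W$ to grow at least quadratically away from its zero set, and so leave out the potentials $|1-|p|^2|^\beta$, $\beta>2$, considered by Jin and Kohn.

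We study degenerate potentials with the method of integral curves that Lorent used to characterize minimizers on a ball. If the zero set is a proper closed subset of the circle, compactness holds for every $W$. If it is the whole circle, compactness and the rigidity theorem of Jabin, Otto, Perthame hold for every $W$ as soon as the energy is bounded by some positive power of $\ep$, and this rate is optimal. Bounded energy is not enough: for every $\beta>2$, each $1$-Lipschitz function is a limit of functions whose energy tends to zero. So $\beta=2$ is the exact threshold for compactness.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and for $u\in W^{2,2}(\Omega)$ set
\begin{equation}\label{energy}
I_\ep(u):=\int_\Omega \ep^{-1}W(Du)+\ep|D^2u|^2\,dx .
\end{equation}
Throughout, the \emph{potential} $W:\R^2\to[0,\infty)$ is continuous, $\liminf_{|p|\to\infty}W(p)/|p|>0$, and the zero set $K:=W^{-1}(0)$ is nonempty. Aviles and Giga \cite{AG} introduced the case $W(p)=(1-|p|^2)^2$ as a model for liquid crystals. Jin and Kohn \cite{JK} also considered the other powers
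\[
W_\beta(p):=\big|1-|p|^2\big|^\beta .
\]

Suppose $\ep_k\to0$ and $I_{\ep_k}(u_k)$ is bounded. Then $\dist(Du_k,K)\to0$ in $L^1$. After adding constants, a subsequence of $u_k$ converges weakly in $W^{1,1}$ to a function $u$ with $Du\in\operatorname{conv}K$; we call $u$ a \emph{weak limit}. If $Du(x)$ is an extreme point of $\operatorname{conv}K$ for a.e.\ $x$, the Young measure is a Dirac mass and the convergence is strong. We say \emph{compactness holds} for $W$ if $(Du_k)$ is precompact in $L^1(\Omega)$ for every such sequence.

Call a locally Lipschitz function $u$ a \emph{zero energy state} if $|Du|=1$ a.e.\ and
\begin{equation}\label{kin}
\xi\cdot D\,\mathbf 1_{\{D^\perp u\cdot\xi>0\}}=0\quad\text{in distributions, for every }\xi\in S^1 .
\end{equation}
The following results are the foundation of the theory.

\begin{theorem}[\cite{ADM}, \cite{DKMO}, \cite{JOP}]\label{known}
\hfill
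\begin{enumerate}
\item Compactness holds for $W_2$, and if $I_{\ep_k}(u_k)\to0$ then every weak limit is a zero energy state.
\item The gradient of a zero energy state $u$ is continuous outside a locally finite set. If $x_0$ is a point of discontinuity, then $u=u(x_0)\pm|x-x_0|$ on every convex neighbourhood of $x_0$ in the domain. A zero energy state on $\R^2$ is affine or is such a cone.
\end{enumerate}
\end{theorem}

Compactness was proved by Ambrosio, De Lellis, Mantegazza \cite{ADM} and by DeSimone, Kohn, M\"uller, Otto \cite{DKMO}. The statements on zero energy states are due to Jabin, Otto, Perthame \cite{JOP}. There is also a kinetic proof of compactness \cite{JP}, and the theorem has been extended to unoriented fields \cite{GMPS} and to strictly convex $C^1$ norms \cite{LLP}.

These proofs rest on the fact that the energy controls entropy productions, through a quantity such as $\int|1-|Du|^2||D^2u|$. This is available for $W_\beta$ with $1\le\beta\le2$, but not for $\beta>2$. A jump of $Du$ of small size $b$ formally costs $b^{\beta+1}$ per unit length, and a microstructure in \cite{ADM} shows that for $\beta>2$ the resulting line energy is not lower semicontinuous (see also \cite{BM}). To our knowledge it has remained open whether compactness holds for any $\beta>2$, and what can be said for general degenerate potentials. The purpose of this paper is to answer the first question and to give sharp results on the second.

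Our starting point is the note \cite{L} of Lorent, which characterizes minimizers for $W_2$ on a ball without using entropies. The idea there is to bound the number of critical points of $u$ by the energy, to follow an integral curve of $Du$ that stays away from them, and to conclude by the Pythagorean theorem that this curve is nearly straight. The idea makes little use of the shape of $W$, and it gives the next two theorems. Let $\widehat K$ be the union of $K$ and the bounded components of $\R^2\setminus K$.

\begin{theorem}\label{Tarc}
For every potential $W$, every weak limit $u$ of a sequence of bounded energy satisfies $Du\in\widehat K$ a.e. In particular compactness holds whenever $K$ is a proper closed subset of $S^1$, or of any strictly convex closed curve.
\end{theorem}

\begin{theorem}\label{Tpower}
Let $W$ be any potential with $K\subset S^1$ and let $\alpha>0$. If $\ep_k\to0$ and $I_{\ep_k}(u_k)\le\ep_k^\alpha$, then $(Du_k)$ is precompact in $L^1(\Omega)$ and every weak limit is a zero energy state.
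\end{theorem}

For $K=S^1$ the set $\widehat K$ is the closed disc. It turns out that all of it is attained, and that the rate in Theorem \ref{Tpower} cannot be weakened.

\begin{theorem}\label{Tfail}
\hfill
\begin{enumerate}
\item Suppose $K=S^1$ and $W(p)=o\big((1-|p|)^2\big)$ as $|p|\uparrow1$. For every $1$-Lipschitz $u:\R^2\to\R$ there are smooth $u_\ep$ with $u_\ep\to u$ uniformly on $\Omega$ and $I_\ep(u_\ep)\to0$. In particular compactness fails for $W_\beta$ for every $\beta>2$.
\item Let $\varphi:(0,1)\to(0,1]$ satisfy $\ep^{-\alpha}\varphi(\ep)\to\infty$ as $\ep\to0$, for every $\alpha>0$. Then there are a potential with $K=S^1$, numbers $\ep_k\to0$ and functions $u_k\to0$ uniformly on $\Omega$ with $I_{\ep_k}(u_k)\le\varphi(\ep_k)$.
\end{enumerate}
\end{theorem}

Thus among the potentials $W_\beta$, $\beta\ge1$, compactness holds if and only if $\beta\le2$. For $\beta>2$ and convex $\Omega$, the $\Gamma$-limit of $I_\ep$ in $L^1$ is $0$ on $1$-Lipschitz functions and $+\infty$ elsewhere. So walls do not merely become cheaper, as in \cite{ADM}: they cost nothing. Yet by Theorem \ref{Tarc}, removing an arbitrarily short open arc from the zero set restores compactness, however flat $W$ is.

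For the Dirichlet problem we obtain the following.

\begin{corollary}\label{Cor}
Let $K=S^1$, let $\Omega$ be convex, and let $e(\ep)$ be the minimum of $I_\ep$ over $W^{2,2}\cap W^{1,2}_0(\Omega)$.
\begin{enumerate}
\item If $\Omega$ is a disc, minimizers converge in $W^{1,1}$, up to sign, to $\dist(\cdot,\partial\Omega)$.
\item If $\Omega$ is not a disc, then $\ep^{-\alpha}e(\ep)\to\infty$ for every $\alpha>0$.
\item If $\Omega$ is a square and $W=W_\beta$ with $\beta>2$, then $e(\ep)\to0$.
\end{enumerate}
\end{corollary}

Besides \cite{L} we borrow the following ideas. Integral curves were used in related problems in \cite{JOP}, and together with the Poincar\'e--Bendixson theorem in \cite{DKO}, \cite{IO}. Covering the defects by bad discs goes back to \cite{BBH}. The proof of Theorem \ref{Tpower} applies the results of \cite{DKMO} and \cite{JOP} to an auxiliary function. Replacing a wall by a microstructure to lower its cost is the idea of the examples in \cite{ADM} and, in higher dimensions, \cite{DL}.

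We do not determine the exact order of $e(\ep)$ in Corollary \ref{Cor}(3). We also do not decide compactness when $K=S^1$ and $W$ degenerates on only part of the circle.

\section{Proof sketch}

Let $v$ be the mollification of $u$ at scale $\ep$. Outside a union of $\ep$-squares whose total side length is at most $C_\delta I_\ep(u)$, the gradient $Dv$ is within $\delta$ of $K$. Suppose $K\subset S^1$. Along the solution of $\dot X=Dv(X)$ the function $v$ then grows at rate almost $1$, except in the bad squares. If this curve is long, the limit function has slope $1$, and compactness follows.

The one thing that can go wrong is that the curve is trapped at a local maximum. If $K\ne S^1$, the direction of $Dv$ extends across the bad squares without zeros, and the Poincar\'e--Bendixson theorem rules out trapping. This gives Theorem \ref{Tarc}.

If $K=S^1$ there are traps, and we count them at every scale $s$ as the places where $Dv*\rho_s$ is small. Suppose the traps of scale at most $s/\Lambda$ have small total size in some disc of radius comparable to $s$. Then integral curves can be continued across them, and the Pythagorean theorem shows that $v$ is close to a function of small entropy production. By Theorem \ref{known} the only possible trap at scale $s$ is then a single vortex, which is also visible at a much larger scale. The constants in the resulting recursion do not depend on $\Lambda$, so we lose only an arbitrarily small power of $\ep$ over all scales. This gives Theorem \ref{Tpower}.

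For Theorem \ref{Tfail} we create many traps on purpose. A wall between the gradients $(\cos\theta,\pm\sin\theta)$ can be split into walls with angles $\theta\pm\delta$, by adding walls of strength $\delta$ and relative length $\delta^{-1}$. On repeating this, $\cos\theta$ performs a martingale and comes close to $\pm1$ after about $\delta^{-2}$ steps. What remains are walls of strength $\delta$ and total length $\delta^{-3}$, and these cost $\delta^{\beta-2}$.

\section{The ODE}

We write $B_r(x)$ for an open disc and $N_r(S)$ for the open $r$-neighbourhood of $S$. The letter $c$ denotes constants depending only on $W$; constants $C_\delta$, $C_M,\dots$ may also depend on their subscripts. Fix a smooth radial probability density $\rho$ supported in $B_1(0)$, and let $\rho_t=t^{-2}\rho(\cdot/t)$. Given $u$ and $\ep$, define
\[
\mu:=\big(\ep^{-1}W(Du)+\ep|D^2u|^2\big)\,dx,\qquad v:=u*\rho_\ep,\qquad m_t(x):=\int Dv(x-ty)\rho(y)\,dy .
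\]
The field $m_t(x)$ is smooth in $(x,t)$ and $m_0=Dv$.

A \emph{scale} is a number $s=2^j\ep$ with $j\ge0$ an integer. Let $\GG_s$ be the family of closed squares of the grid $s\Z^2$. For $Q\in\GG_s$ we write $\ell(Q)=s$, and $Q^*$ is the concentric square of side $5s$. Put $T_\ep=[0,\ep]$ and $T_s=[s/2,s]$ for $s>\ep$.

\begin{lemma}\label{Lbad}
\hfill
\begin{enumerate}
\item For each $\delta>0$ there is $\eta_\delta>0$ with the following property. If $Q\in\GG_s$, $Q^*\subset\Omega$ and $\mu(Q^*)\le\eta_\delta\,\ep$, then $\dist(m_t(x),K)\le\delta$ for all $x\in Q$ and $t\in T_s$.
\item If $F$ is convex and $N_\ep(F)\subset\Omega$, then $\osc_F v\le c\diam F+c\,\mu(N_\ep(F))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\xi$ be the mean of $Du$ over $Q^*$. By Poincar\'e's inequality and $s\ge\ep$, the mean of $|Du-\xi|^2+W(Du)$ over $Q^*$ is at most $c\eta_\delta$. Since $W$ has a positive lower bound outside each neighbourhood of $K$, we get $\dist(\xi,K)\le\delta/2$ when $\eta_\delta$ is small. The vector $m_t(x)$ is the average of $Du$ against a probability density that is supported in $Q^*$ and bounded by $cs^{-2}$. Hence $|m_t(x)-\xi|\le c\sqrt{\eta_\delta}\le\delta/2$.

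(2) We have $|p|\le c(1+W(p))$, so $|Dv|\le c+c\,W(Du)*\rho_\ep$. The integral of $\rho_\ep$ along any line is at most $c/\ep$. Integrating along a segment in $F$ gives the claim.
\end{proof}

Call $Q\in\GG_\ep$ \emph{$\delta$-bad} if $\mu(Q^*)>\eta_\delta\ep$. The squares $Q^*$ have bounded overlap. So if $N_{5\ep}(S)\subset\Omega$, then
\begin{equation}\label{badsum}
\sum_{Q\ \delta\text{-bad},\ Q\cap S\ne\emptyset}\ell(Q)\le C_\delta\,\mu(N_{5\ep}(S)),
\end{equation}
and $\dist(Dv,K)\le\delta$ at all points of $S$ outside these squares.

\begin{lemma}\label{Lode}
Let $B$ be an open disc and let $f$ be smooth near $\overline B$. Let $\mathcal F$ be a finite family of nonempty compact subsets of $\overline B$, and put
\[
\Theta:=\sum_{F\in\mathcal F}\big(\diam F+\osc_F f\big).
\]
Suppose $0<\lambda\le|Df|\le\lambda'$ on $\overline B\setminus\bigcup\mathcal F$, where $\lambda\le1$. Then
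\begin{equation}\label{upper}
|f(x)-f(y)|\le\lambda'|x-y|+\Theta\quad\text{for all }x,y\in\overline B .
\end{equation}
Suppose in addition that some smooth vector field $V$, defined near $\overline B$ and without zeros in $\overline B$, is a positive multiple of $Df$ on $\overline B\setminus\bigcup\mathcal F$. Then for every $x\in B$ there are $y^\pm\in\partial B$ with
\begin{equation}\label{lower}
\pm\big(f(y^\pm)-f(x)\big)\ge\lambda|y^\pm-x|-\Theta .
\end{equation}
\end{lemma}

\begin{proof}
Let $X:[0,T]\to\overline B$ be a smooth path and put $b_0=0$. Given $b_{i-1}$ and $F_1,\dots,F_{i-1}$, let $a_i\ge b_{i-1}$ be the first time at which $X$ lies in a member $F_i$ of $\mathcal F$ not yet chosen. Let $b_i$ be the last time at which $X$ lies in $F_i$. If there is no such $a_i$, set $a_i=T$ and stop.

The sets $F_i$ are distinct, and $X$ avoids $\bigcup\mathcal F$ on each interval $(b_{i-1},a_i)$. Let $\mathcal L$ be the total length of $X$ on these intervals. Both $X(a_i)$ and $X(b_i)$ lie in $F_i$, so
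\[
\mathcal L\ge|X(T)-X(0)|-\sum_{F}\diam F,\qquad \sum_i|f(X(b_i))-f(X(a_i))|\le\sum_F\osc_Ff .
\]
Taking for $X$ the segment from $x$ to $y$ gives \eqref{upper}.

Now let $\dot X=V(X)$ with $X(0)=x$. If $X$ stayed in $B$ for all positive times, the Poincar\'e--Bendixson theorem would give a periodic orbit in $\overline B$, and this orbit would enclose a zero of $V$. So $X$ first reaches $\partial B$ at some point $y^+=X(T)$. On the intervals $(b_{i-1},a_i)$ it moves in the direction of $Df$, so there $f$ gains at least $\lambda\mathcal L$ in total. This proves \eqref{lower} for $y^+$. For $y^-$ use $-f$ and $-V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tarc}]
Let $\mu_k,v_k$ correspond to $u_k,\ep_k$. Along a subsequence, $v_k\to u$ in $L^1_{loc}$ and $\mu_k$ converges weakly$^*$ to a finite measure $\mu_\infty$. At almost every $x_0\in\Omega$ the function $u$ is differentiable and $\mu_\infty(\overline{B_{2R}(x_0)})=O(R^2)$ as $R\to0$. Fix such a point and suppose $p:=Du(x_0)\notin\widehat K$.

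Join $p$ to infinity by a simple polygonal ray that misses $K$. Off this ray, $q-p$ has a smooth argument. Multiplying it by a cutoff, we find $\delta\in(0,1)$ and $\vartheta\in C_c^\infty(\R^2)$ such that $\dist(p,K)\ge2\delta$ and
\[
(\cos\vartheta(q),\sin\vartheta(q))=\frac{q-p}{|q-p|}\quad\text{whenever }\dist(q,K)\le\delta .
\]

Let $B=B_R(x_0)$ with $R$ small, $f_k=v_k-p\cdot x$ and $f=u-p\cdot x$. We apply Lemma \ref{Lode} to $f_k$ with
\[
V=(\cos\vartheta(Dv_k),\sin\vartheta(Dv_k)),\qquad \lambda=\delta,\qquad \lambda'=\delta+\max_{q\in K}|q-p|,
\]
and with $\mathcal F$ the family of nonempty intersections of $\overline B$ with $\delta$-bad squares. By \eqref{badsum} and Lemma \ref{Lbad}(2),
\[
\limsup_k\Theta_k\le\Theta_R:=C_\delta\,\mu_\infty(\overline{B_{2R}(x_0)})=O(R^2).
\]

Average \eqref{upper} over $y\in B\cap B_r(x)$, let $k\to\infty$ and then $r\to0$. Since $f$ is Lipschitz, this shows $\limsup_k\sup_{\overline B}|f_k-f|\le\Theta_R$. Now \eqref{lower} at $x_0$ gives
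\[
\max_{\partial B}f-f(x_0)\ge\delta R-3\Theta_R .
\]
The left side is $o(R)$ because $Df(x_0)=0$. This is a contradiction, so $Du\in\widehat K$ a.e.

If $K$ is a proper closed subset of a strictly convex closed curve, then $\widehat K=K$ and every point of $K$ is extreme in $\operatorname{conv}K$. Hence the convergence is strong.
\end{proof}

\section{Counting critical points}

In this section $K\subset S^1$. For $f$ continuous on a closed disc $\overline B$, let $g(f,B)$ be the infimum of the numbers $g\ge0$ such that
\begin{itemize}
\item[(a)] $|f(x)-f(y)|\le|x-y|+g$ for all $x,y\in\overline B$;
\item[(b)] for each $x\in B$ there are $y^\pm\in\partial B$ with $\pm(f(y^\pm)-f(x))\ge|y^\pm-x|-g$.
\end{itemize}
For $h>0$ and a bounded set $S$ define
\[
G_h(f,S):=\sum_{z\in S\cap h\Z^2}g(f,B_{8h}(z)).
\]

We use the following facts from \cite[Sections 2 and 3]{DKMO}. There is a class of fields $\Phi\in C_c^\infty(\R^2;\R^2)$, called entropies, with these properties.
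\begin{itemize}
\item[(E1)] For each entropy $\Phi$ there is $\Psi\in C_c^\infty(\R^2;\R^2)$ such that $\dv\Phi(m)=\Psi(m)\cdot D(1-|m|^2)$ for all smooth divergence free $m$.
\item[(E2)] If $|m_k|\to1$ in $L^1_{loc}$ and $\dv\Phi(m_k)$ is precompact in $H^{-1}_{loc}$ for every entropy, then the Young measures generated by $m_k$ are Dirac masses, so $m_k$ is precompact in $L^1_{loc}$.
\item[(E3)] For $\xi\in S^1$, the map $q\mapsto\xi\mathbf 1_{\{q\cdot\xi>0\}}$ is a bounded pointwise limit of entropies on $S^1$.
\end{itemize}

\begin{lemma}\label{Lrig}
Let $U$ be an open disc or the plane, and let $h_k\to0$. Let $f_k$ be continuous functions such that, for each compact $S\subset U$, $G_{h_k}(f_k,S)$ is defined for large $k$ and tends to $0$. Then after adding constants, a subsequence of $f_k$ converges in $L^1_{loc}(U)$ to a zero energy state.
\end{lemma}

\begin{proof}
By a diagonal argument it suffices to work in a fixed disc $U'\subset\subset U$.

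\emph{Step 1.} We construct smooth functions $\tilde w_k$ such that $\tilde w_k-f_k\to0$ uniformly on $U'$ and
\begin{equation}\label{small}
\int_{U'}\big||D\tilde w_k|-1\big|+\min\big\{1,\big||D\tilde w_k|-1\big|\big\}\,|D^2\tilde w_k|\,dx\to0 .
\end{equation}

\emph{Proof of Step 1.} We drop the index $k$. For $z\in h\Z^2$ near $U'$ put
\[
g_z:=g(f,B_{8h}(z))+h^3,\qquad \bar g_z:=\max_{|z'-z|\le2h}g_{z'},\qquad w_z(x):=\max_{y\in\partial B_{8h}(z)}\big(f(y)-|y-x|\big).
\]
The function $w_z$ is $1$-Lipschitz, and by (a) and (b) we have $|w_z-f|\le g_z$ on $B_{8h}(z)$. The function $w_z+|x-z|^2/(8h)$ is convex on $B_{4h}(z)$, so the measure $D^2w_z$ has mass at most $ch$ in $B_{2h}(z)$.

Take a smooth partition of unity $\zeta_z\ge0$ with $\zeta_z$ supported in $B_h(z)$ and $|D^j\zeta_z|\le ch^{-j}$ for $j=1,2$. Let $w=\sum\zeta_zw_z$. Then
\begin{align*}
Dw&=\sum\zeta_zDw_z+(w_z-f)D\zeta_z,\\
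D^2w&=\sum\zeta_zD^2w_z+D\zeta_z\otimes Dw_z+Dw_z\otimes D\zeta_z+(w_z-f)D^2\zeta_z .
\end{align*}
Choose $\sigma<h/4$ so small that, near $U'$, $f$ varies by at most $h^3$ over distances $\sigma$. Put $\tilde w=w*\rho_\sigma$. Let $S_z$ be the square of side $h$ centred at $z$. By the above,
\begin{equation}\label{hess}
\sup_{S_z}|\tilde w-f|\le2\bar g_z,\qquad\int_{S_z}|D^2\tilde w|\,dx\le c(h+\bar g_z).
\end{equation}

Fix $x\in S_z$. Take $y^-$ from (b) for the disc $B_{8h}(z)$ and let $\nu=(x-y^-)/|x-y^-|$. Applying (a) to $y^-$ and $x-h\nu$ gives $f(x)-f(x-h\nu)\ge h-2\bar g_z$. Hence
\begin{equation}\label{back}
f(x')-f(x'-h\nu)\ge h-4\bar g_z\quad\text{for all }x'\in B_\sigma(x).
\end{equation}

Let $x'\in B_\sigma(x)$, and suppose $\zeta_{z'}(x')\ne0$ and $\xi=Dw_{z'}(x')$ exists. Then $|z'-z|\le2h$ and $\xi=(y-x')/|y-x'|$, where $y$ attains the maximum defining $w_{z'}(x')$. We have $f(y)-|y-x'|\ge f(x')-\bar g_z$. Applying (a) to $y$ and $x'+h\xi$ gives
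\[
f(x'+h\xi)-f(x')\ge h-2\bar g_z .
\]
We add this to \eqref{back} and use (a) once more, to get $2h-6\bar g_z\le h|\xi+\nu|+\bar g_z$. Since $\xi$ and $\nu$ are unit vectors,
\[
1-\xi\cdot\nu=\tfrac12\big(4-|\xi+\nu|^2\big)\le14\,\bar g_z/h .
\]
Therefore $1-c\bar g_z/h\le Dw\cdot\nu\le|Dw|\le1+c\bar g_z/h$ a.e.\ in $B_\sigma(x)$. Averaging, we obtain $||D\tilde w(x)|-1|\le c\bar g_z/h$.

Together with \eqref{hess}, this bounds the integral in \eqref{small} over $S_z$ by $c\bar g_z$. By hypothesis, the sum of $\bar g_z$ over the squares $S_z$ meeting $U'$ tends to zero. This proves Step 1.

\emph{Step 2.} We pass to the limit. Let $n_k=D^\perp\tilde w_k$. By (E1),
\[
\dv\Phi(n_k)=\dv\big((1-|n_k|^2)\Psi(n_k)\big)-(1-|n_k|^2)\dv\Psi(n_k).
\]
Since $\Psi$ has compact support, \eqref{small} shows that the first term tends to $0$ in $H^{-1}(U')$ and the second in $L^1(U')$. The fields $\Phi(n_k)$ are bounded, so by Murat's lemma \cite{Mu} the left side is precompact in $H^{-1}_{loc}$. By (E2), a subsequence of $n_k$ converges in $L^1_{loc}$ to a unit field $D^\perp f$. This field satisfies $\dv\Phi(D^\perp f)=0$ for every entropy, and (E3) gives \eqref{kin}. Up to constants, $\tilde w_k$ and hence $f_k$ converge to $f$ in $L^1_{loc}(U')$.
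\end{proof}

\begin{lemma}\label{Lvortex}
There is $M_0$ such that for each $M\ge M_0$ there are $A\ge2M$ and $\kappa\in(0,\frac1{100})$ with the following property. Let $f$ be continuous on $B_{2A}(0)$, let $h\le\kappa$, and suppose $G_h(f,B_A(0))\le\kappa$. Then the set
\[
Y:=\Big\{x\in\overline{B_M(0)}:\ |D(f*\rho_t)(x)|\le\tfrac12\text{ for some }t\in[\tfrac12,1]\Big\}
\]
has diameter at most $9$, and $|D(f*\rho_M)|\le\frac12$ on $Y$.
\end{lemma}

\begin{proof}
Suppose not, and take counterexamples $f_k$ with $A=k$ and $\kappa=1/k$. By Lemma \ref{Lrig} and Theorem \ref{known}(2), we may assume $f_k\to f$ in $L^1_{loc}(\R^2)$, where $f$ is affine with $|Df|=1$ or $f=\pm|x-x_0|$. Then $D(f_k*\rho_t)\to D(f*\rho_t)$ uniformly for $x\in\overline{B_M(0)}$ and $t\in[\frac12,M]$.

If $f$ is affine, $Y_k$ is empty for large $k$. If $f$ is a cone, then $|D(f*\rho_t)(x)|\ge1-2/|x-x_0|$ for $t\le1$, so $Y_k\subset B_{9/2}(x_0)$ for large $k$. Moreover $D(f*\rho_M)$ vanishes at $x_0$ and has Lipschitz constant at most $c/M$. Its length on $B_{9/2}(x_0)$ is therefore at most $\frac14$ if $M_0$ is large. In both cases $f_k$ satisfies the conclusion for large $k$, a contradiction.
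\end{proof}

We return to $u$ and $v$. A square $Q\in\GG_s$ with $Q^*\subset\Omega$ is called \emph{critical} if $|m_t(x)|\le\frac12$ for some $x\in Q$ and $t\in T_s$. It is essential that the constant $c$ in the next lemma does not depend on $\delta$.

\begin{lemma}\label{Ldefect}
Let $\delta\in(0,\frac12)$, let $h$ be a scale, let $R\ge20h$, and suppose $B_{2R}(x_0)\subset\Omega$. Then
\[
G_h(v,B_R(x_0))\le\frac{c\,\delta R^2}{h}+c\sum_{\substack{Q\subset B_{2R}(x_0)\ \mathrm{critical}\\ \ell(Q)\le h}}\ell(Q)+C_\delta\,\mu(B_{2R}(x_0)).
\]
\end{lemma}

\begin{proof}
Let $z\in B_R(x_0)\cap h\Z^2$ and $B=B_{8h}(z)$. Let $\mathcal C$ be the family of critical squares of side at most $h$ that meet $\overline B$. The lemma follows by summing over $z$ the inequality
\begin{equation}\label{oneball}
g(v,B)\le16\delta h+c\sum_{Q\in\mathcal C}\ell(Q)+C_\delta\,\mu(B_{20h}(z)).
\end{equation}
We always have $g(v,B)\le16h+\osc_{\overline B}v$. So if $\mathcal C$ contains a square of side $h$, then \eqref{oneball} follows from Lemma \ref{Lbad}(2).

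Otherwise $m_h\ne0$ on $\overline B$. Define
\begin{align*}
Z&:=\{x\in\overline B:\ m_t(x)=0\text{ for some }t\in[0,h]\},\\
O&:=\{x\in B_{9h}(z):\ |m_t(x)|<\tfrac12\text{ for some }t\in[0,h]\}.
\end{align*}
The set $Z$ is compact, $O$ is open and contains $Z$, and $\mathcal C$ covers $O\cap\overline B$. Choose $\chi\in C_c^\infty(O;[0,1])$ with $\chi=1$ on $Z$, and put
\[
V(x):=m_{h\chi(x)}(x).
\]
On $Z$ we have $V=m_h\ne0$. On $\overline B\setminus Z$ we have $V\ne0$ by the definition of $Z$. Outside $O$ we have $V=Dv$.

Consider the squares of $\mathcal C$ together with the $\delta$-bad squares meeting $\overline B$, and keep those that are maximal under inclusion. Let $\mathcal F$ consist of their intersections with $\overline B$. The maximal squares have disjoint interiors and sides at least $\ep$, so their $\ep$-neighbourhoods have bounded overlap. By Lemma \ref{Lbad}(2) and \eqref{badsum},
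\[
\Theta\le c\sum_{Q\in\mathcal C}\ell(Q)+C_\delta\,\mu(B_{20h}(z)).
\]
Lemma \ref{Lode} with $\lambda=1-\delta$ and $\lambda'=1+\delta$ gives $g(v,B)\le16\delta h+\Theta$, and \eqref{oneball} follows.
\end{proof}

\begin{lemma}\label{Lcount}
Suppose $B_6(0)\subset\Omega$ and let $E=I_\ep(u)$. For a square $Q$ put $d_Q:=\dist(Q,\R^2\setminus B_1(0))$, and for a scale $s$ put
\[
a(s):=s\sum_{\substack{Q\in\GG_s\ \mathrm{critical}\\ Q\subset B_1(0)}}d_Q .
\]
Then for each $\alpha\in(0,1)$ and every scale $s$,
\[
a(s)\le C_\alpha\big(1+E\ep^{-\alpha}\big)s^\alpha .
\]
\end{lemma}

\begin{proof}
Note that $a(s)=0$ for $s\ge2$. By Lemma \ref{Lbad}(1), a critical square has $\mu(Q^*)>\eta_{1/4}\ep$. Hence
\begin{equation}\label{base}
a(s)\le cEs/\ep\quad\text{for every scale }s.
\end{equation}

Let $M\ge\max\{M_0,2\}$ be a power of $2$, and take $A,\kappa$ from Lemma \ref{Lvortex}. Let $\Lambda\ge1/\kappa$ be a power of $2$.

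\emph{Step 1.} For scales $s$ with $\Lambda\ep\le s<2$ we show
\begin{equation}\label{rec}
a(s)\le\frac{242}{M}\,a(Ms)+C_M\sum_{\text{scales }t\le s/\Lambda}a(t)+C_{M,\Lambda}(E+s).
\end{equation}

\emph{Proof of Step 1.} Put $h=s/\Lambda$, which is a scale. Each $Q\in\GG_s$ lies in a unique $P\in\GG_{Ms}$, whose centre $x_P$ belongs to $h\Z^2$. We split the sum defining $a(s)$ according to three types of $P$.

The first type is $d_P<4As$. The corresponding squares $Q\subset B_1(0)$ lie within $6As$ of $\partial B_1(0)$. There are at most $cA/s$ of them, and they contribute at most $cA^2s$.

For all other $P$ we have $B_{2As}(x_P)\subset B_1(0)$, and every square $Q\subset B_{2As}(x_P)$ satisfies
\begin{equation}\label{weights}
d_P/2\le d_Q\le2d_P .
\end{equation}

The second type is $d_P\ge4As$ and $G_h(v,B_{As}(x_P))\le\kappa s$. We apply Lemma \ref{Lvortex} to $f(x)=v(x_P+sx)/s$, with lattice spacing $1/\Lambda$. It shows that $P$ contains at most $11^2$ critical squares of side $s$, and that $P$ is itself critical if it contains one. By \eqref{weights}, this type contributes at most $242\,a(Ms)/M$.

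The third type is $d_P\ge4As$ and $G_h(v,B_{As}(x_P))>\kappa s$. We use Lemma \ref{Ldefect} with $R=As$. Its first term equals $c\delta A^2\Lambda s$, and we fix $\delta=\delta(M,\Lambda)$ so that this is at most $\kappa s/2$. Multiplying by $d_P\le1$ and using \eqref{weights}, we get
\[
\frac\kappa2\,s\,d_P\le c\sum_{\substack{Q\subset B_{2As}(x_P)\ \mathrm{critical}\\ \ell(Q)\le h}}\ell(Q)\,d_Q+C_\delta\,\mu(B_{2As}(x_P)).
\]
The square $P$ contributes at most $2M^2s\,d_P$ to $a(s)$, and no point lies in more than $cA^2$ of the discs $B_{2As}(x_P)$. Summing over $P$ gives \eqref{rec}, with $C_M$ independent of $\Lambda$.

\emph{Step 2.} Let $H=\max_s s^{-\alpha}a(s)$, which is finite. For $s<\Lambda\ep$, \eqref{base} gives $s^{-\alpha}a(s)\le c\Lambda E\ep^{-\alpha}$. For the other scales, \eqref{rec} gives
\[
s^{-\alpha}a(s)\le\Big(242M^{\alpha-1}+\frac{C_M\Lambda^{-\alpha}}{1-2^{-\alpha}}\Big)H+C_{M,\Lambda}\big(E\ep^{-\alpha}+2\big).
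\]
Choose first $M$ and then $\Lambda$ so large that the coefficient of $H$ is at most $\frac12$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tpower}]
We may assume $\alpha<1$. Let $u$ be a weak limit. It suffices to show that $u$ is a zero energy state near each $x_0\in\Omega$. Indeed this property is local, and $|Du|=1$ forces strong convergence.

Replacing $u_k$ by $u_k(x_0+r\,\cdot)/r$ and $\ep_k$ by $\ep_k/r$ multiplies the energy by $1/r$. So we may assume $x_0=0$, $B_6(0)\subset\Omega$ and $E_k:=I_{\ep_k}(u_k)\le C\ep_k^\alpha$, with $C$ independent of $k$. Lemma \ref{Lcount} gives $a_k(s)\le Cs^\alpha$ at all scales. Squares in $B_{1/2}(0)$ have $d_Q\ge\frac12$. Hence for scales $h\le\frac1{80}$, Lemma \ref{Ldefect} gives
\[
G_h(v_k,B_{1/4}(0))\le c\,\delta/h+Ch^\alpha+C_\delta E_k .
\]
Let $\delta_k\to0$ so slowly that $C_{\delta_k}E_k\to0$ and $\sqrt{\delta_k}\ge\ep_k$, and choose a scale $h_k\in[\sqrt{\delta_k},2\sqrt{\delta_k})$. Then $G_{h_k}(v_k,B_{1/4}(0))\to0$. Since $v_k\to u$ in $L^1_{loc}$, Lemma \ref{Lrig} shows that $u$ is a zero energy state on $B_{1/4}(0)$.
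\end{proof}

\section{The microstructure}

Call a continuous function $f:\R^2\to\R$ \emph{polyhedral} if it is affine, with $|Df|=1$, on each component of the complement of finitely many lines. Suppose $Df$ jumps at a point that lies on only one of these lines. The tangential derivative is continuous there. So nearby, in suitable orthonormal coordinates,
\begin{equation}\label{normal}
f(x)=\mathrm{const}\pm\big(x_1\cos\theta+|x_2|\sin\theta\big),\qquad\theta\in(0,\pi).
\end{equation}
We then speak of a \emph{wall} of \emph{angle} $\theta$ and \emph{strength} $\sin\theta$. The strength is half the size of the jump of $Df$.

\begin{lemma}\label{Lmicro}
Let $f$ be polyhedral. There is $L\ge1$ with the following property. For all sufficiently small $\delta,\tau>0$ there are $C,\gamma>0$ such that, for all sufficiently small $\sigma>0$, some smooth function $u$ satisfies $|u-f|\le3\tau$, $|Du|\le1$ and
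\begin{gather}
\int_\Omega|D^2u|^2\,dx\le\frac{cL}{\delta\sigma},\qquad
\big|\Omega\cap\{|Du|<1\}\big|\le\frac{cL\sigma}{\delta^3},\label{m1}\\
\big|\Omega\cap\{|Du|<\cos\delta\}\big|\le C\sigma^{1+\gamma}.\label{m2}
\end{gather}
\end{lemma}

\begin{proof}
Write $\mathbf e(t)=(\cos t,\sin t)$. In this proof $C$ may depend on $f,\Omega,\delta,\tau$, but not on $\sigma$ or on the index $n$ below.

\emph{Step 1. The basic move.} Let $f=x_1\cos\theta+|x_2|\sin\theta$ with $\delta<\theta<\pi-\delta$; the other cases of \eqref{normal} differ by a sign and a constant. Let $y_-$ and $y_+=y_-+(l,0)$ be points of the axis, with $l>0$. The rays from $y_\pm$ in the directions $\mathbf e(\theta\pm\delta/2)$ meet at a point $z$. The line through $z$ in direction $\mathbf e(\theta)$ cuts $[y_-,y_+]$ at a point $y_0$. Redefine $f$ as
\[
f(z)+\mathbf e(\theta\pm\delta)\cdot(x-z)\quad\text{on the triangle with corners }y_\pm,\ y_0,\ z,
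\]
and by even reflection in the axis on the two mirror triangles.

Since $(\mathbf e(t)-\mathbf e(t'))\cdot\mathbf e(\frac{t+t'}2)=0$, the new function is continuous across $[y_\pm,z]$ and $[y_0,z]$. So it is polyhedral. It has six new walls off the axis, each of strength at most $\sin\delta$. By the law of sines each has length at most $l/\sin\delta$.

The segments $[y_\pm,y_0]$ are now walls of angle $\theta\pm\delta$. Let $(p_1,p_2)$ be the mean over $[y_-,y_+]$ of the upper trace of the new gradient, so that $p_2$ is the mean strength. The values of $f$ at $y_\pm$ have not changed, so $p_1=\cos\theta$. Also $\mathbf e(\theta\pm\delta)\cdot\mathbf e(\theta)=\cos\delta$, so $p_1\cos\theta+p_2\sin\theta=\cos\delta$. Therefore
\begin{equation}\label{drop}
p_2=\sin\theta-\frac{1-\cos\delta}{\sin\theta}\le\sin\theta-(1-\cos\delta).
\end{equation}

For a segment $S$, let $R(S)$ be the open rhombus with diagonal $S$ whose sides make the angle $\delta/4$ with $S$. Each new wall makes an angle greater than $\delta/2$ with both directions of the axis. So the new function has the form \eqref{normal} on $R([y_-,y_0])$ and on $R([y_0,y_+])$. For the same reason it is unchanged on $R(S)$ for every segment $S$ of the axis that does not overlap $[y_-,y_+]$.

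\emph{Step 2. Iteration.} Let $J$ be the union of the walls of $f$ inside a fixed open disc containing $\overline\Omega$, and let $L=1+H^1(J)$. Cut $J$ at the intersection points of the lines defining $f$, and then into segments of length at most $\tau$. Take $\delta$ smaller than all angles between non-parallel lines, and $\tau$ smaller than all distances between parallel ones. Then the rhombi of these segments are disjoint, and $f_0:=f$ has the form \eqref{normal} on each.

Suppose we have a polyhedral $f_n$ and a partition of $J$ into segments with disjoint rhombi, on each of which $f_n$ has the form \eqref{normal}. Let $\mathcal S_n$ be the set of these segments with strength greater than $\sin\delta$. Cut the middle half of each $S\in\mathcal S_n$ into $N$ equal pieces and perform the basic move on every piece. Here $N=N(\delta)$ is so large that all the closed triangles lie in $R(S)$. The triangles over different pieces are translates of one another and have disjoint interiors. This defines $f_{n+1}$, and by Step 1 the refined partition again has the required properties.

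The functions $f_n$ and $f$ are $1$-Lipschitz and agree outside the initial rhombi, so $|f_n-f|\le2\tau$.

Let $L_n$ be the total length of the segments in $\mathcal S_n$, and let $\Sigma_n$ be the integral of the strength over them. Then $L_n\sin\delta\le\Sigma_n\le L_n\le L$, and by \eqref{drop}
\[
\Sigma_{n+1}\le\Sigma_n-\tfrac12(1-\cos\delta)L_n .
\]
With $q=\frac12(1+\cos\delta)<1$ it follows that
\begin{equation}\label{decay}
L_n\le Cq^n,\qquad\sum_nL_n\le cL\delta^{-2}.
\end{equation}
The walls created off $J$ at stage $n$ have total length at most $3L_n/\sin\delta$, and they are never changed again. Call these walls, together with the segments of the partition, the \emph{edges} of $f_n$. We conclude that the edges not in $\mathcal S_n$ have strength at most $\sin\delta$ and total length at most $cL\delta^{-3}$.

Only finitely many angles $\theta$ occur, since each differs from an initial angle by a multiple of $\delta$. So up to similarity only finitely many patterns are inserted. Each is compactly contained in a rhombus $R(S)$ that no other edge enters. By induction there is therefore $\lambda\in(0,1)$, independent of $n$, such that:
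\begin{itemize}
\item the edges of $f_n$ have at most $C\lambda^{-n}$ endpoints;
\item disjoint edges are at distance at least $\lambda^n/C$;
\item edges with a common endpoint meet at an angle of at least $1/C$.
\end{itemize}

\emph{Step 3. Smoothing.} Given a small $\sigma$, let $n$ be the largest integer with $\sigma\le(q\lambda)^n$. Then $q^n\le C\sigma^\gamma$, where $\gamma=\log q/\log(q\lambda)$. Put $u=f_n*\rho_\sigma$. We have $|u-f|\le3\tau$, $|Du|\le1$ and $|D^2u|\le c/\sigma$.

Remove from $\Omega$ the discs of radius $C\sigma$ about the endpoints of the edges. Their total area is at most $C\lambda^{-n}\sigma^2\le Cq^n\sigma$. For each remaining point $x$, the disc $B_\sigma(x)$ meets at most one edge, because $\sigma/\lambda^n\le q^n$ is small.

If it meets none, then $|Du(x)|=1$ and $D^2u(x)=0$. If it meets an edge of strength $b$, then $Du(x)$ lies on the chord between the two values of $Df_n$, and
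\[
|Du(x)|^2\ge1-b^2,\qquad|D^2u(x)|\le cb/\sigma .
\]
For a given edge, such points fill an area of at most $2\sigma$ times its length.

By \eqref{decay}, the removed discs and the points near the edges in $\mathcal S_n$ have total area at most $C\sigma^{1+\gamma}$. The points near the other edges have total area at most $cL\delta^{-3}\sigma$, and at these points $|Du|\ge\cos\delta$ and $|D^2u|\le c\delta/\sigma$. For small $\sigma$ this gives \eqref{m1} and \eqref{m2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tfail}]
Every $1$-Lipschitz $u$ is a uniform limit on $\Omega$ of polyhedral functions. Indeed, take
\[
f(x)=\min_j\Big(u(x_j)+\max_i\xi_i\cdot(x-x_j)\Big),
\]
where $\{x_j\}$ is a fine finite net in $\overline\Omega$ and $\{\xi_i\}$ is a fine finite net in $S^1$.

(1) Fix such an $f$, and let $\omega(\delta)=\max\{W(p):\cos\delta\le|p|\le1\}$. By hypothesis $\omega(\delta)=o(\delta^4)$. For $T>0$, let $u_\ep$ be given by Lemma \ref{Lmicro} with $\sigma=T\ep/\delta$. Then
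\[
I_\ep(u_\ep)\le\frac{cL\ep}{\delta\sigma}+\frac{cL\sigma\,\omega(\delta)}{\ep\delta^3}+\frac{C\sigma^{1+\gamma}}{\ep},
\]
and so
\[
\limsup_{\ep\to0}I_\ep(u_\ep)\le cL\Big(\frac1T+T\,\frac{\omega(\delta)}{\delta^4}\Big).
\]
The right side becomes arbitrarily small if we take first $T$ large and then $\delta$ small. Since $\tau$ and $\sup_\Omega|f-u|$ are also arbitrarily small, a diagonal argument gives the required family.

For $u=0$ we have $|Du_\ep|\to1$ in $L^1$ and $Du_\ep\rightharpoonup0$, so compactness fails.

(2) Take polyhedral functions tending to $0$ uniformly on $\Omega$. Apply Lemma \ref{Lmicro} to the $k$-th of them, with $\tau_k\to0$ and with $\delta_k$ strictly decreasing to $0$. For fixed $k$, put $\ep=\sigma^{1+\gamma/2}$. Then
\[
\ep\int_\Omega|D^2u|^2\,dx+\ep^{-1}\big|\Omega\cap\{|Du|<\cos\delta_k\}\big|\le C_k\,\ep^{\gamma/(2+\gamma)},
\]
which is at most $\varphi(\ep)/2$ for small $\sigma$. Fix such a $\sigma$ with $\ep<1/k$, and call the resulting objects $\ep_k$ and $u_k$.

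Now choose a continuous strictly decreasing function $w:[0,1]\to[0,1]$ with $w(1)=0$ and
\[
w(\cos\delta_k)\le\frac{\ep_k\varphi(\ep_k)}{2|\Omega|}\quad\text{for all }k .
\]
Let $W(p)=w(|p|)$ for $|p|\le1$ and $W(p)=|p|-1$ otherwise. This is a potential with $K=S^1$, and $I_{\ep_k}(u_k)\le\varphi(\ep_k)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
Suppose $u_k=0$ on $\partial\Omega$ and $I_{\ep_k}(u_k)\le\ep_k^\alpha$ for some $\alpha>0$. By Theorem \ref{Tpower}, a subsequence converges in $W^{1,1}$ to a zero energy state $u$ that vanishes on $\partial\Omega$. This function has an interior extremum $x_0$. As $|Du|=1$, the gradient is discontinuous at $x_0$. By Theorem \ref{known}(2), $u=u(x_0)\pm|x-x_0|$ in $\Omega$. So $\Omega$ is a disc and $u=\pm\dist(\cdot,\partial\Omega)$.

Since $\alpha$ is arbitrary, this proves (2). It also proves (1), because on a disc, rounding the tip of the cone at scale $\ep$ shows $e(\ep)=O(\ep\log(\ep^{-1}))$.

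For (3), carry out Step 2 of Lemma \ref{Lmicro} for $f=\dist(\cdot,\partial\Omega)$, with $J$ the two diagonals of the square. All rhombi lie in $\Omega$, so $f_n=0$ on $\partial\Omega$. Extend $f_n$ to the plane by odd reflections in the sides; this creates no walls along them. Since $\rho$ is radial, $f_n*\rho_\sigma$ vanishes on $\partial\Omega$. The estimates of Step 3 and of the proof of Theorem \ref{Tfail}(1) are unchanged, and they give $e(\ep)\to0$.
\end{proof}

\end{document}
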